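\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{Thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Ricci-flat manifolds with cylindrical infinity]{On the Ricci-flat manifolds with cylindrical infinity and a circle symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete Ricci-flat manifolds that are asymptotic to $S^1\times\R^n$, $n\ge 3$, and are invariant under the circle outside a compact set. These spaces model the Poincar\'e-Einstein fillings of $S^1\times S^{n-1}$ when the circle is short.

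The main result is that such a manifold is flat or is the Riemannian Schwarzschild space. Nothing is assumed about the topology or the fixed points of the action. In dimension four, this proves a uniqueness conjecture of Li and Sun for circle-invariant metrics. We also show that the four-dimensional ALF and ALE spaces which are invariant under the circle fibration at infinity are the Gibbons-Hawking spaces and the Taub-bolt space. The proofs use a zero-mass rigidity theorem for orbit spaces with stratified singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

A basic question about complete Einstein manifolds is how far they are determined by their geometry at infinity. The cylinder $S^1(\lambda)\times S^{n-1}$, with a circle of length $2\pi\lambda$, is the classical test case. It is the conformal infinity of a hyperbolic metric on $S^1\times D^n$. When $\lambda$ is small, it is also the conformal infinity of two AdS-Schwarzschild metrics on $D^2\times S^{n-1}$ \cite{HP}. Chang, Yang and Zhang \cite{CYZ} proved that a Poincar\'e-Einstein filling is hyperbolic if it is non-positively curved, if $\lambda$ is large, or if its Weyl energy is small relative to the Yamabe constant of the cylinder. Each of these hypotheses excludes the black holes, and the classification for small $\lambda$ is open.

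If the metrics are rescaled by $\lambda^{-2}$ and $\lambda\to0$, the Einstein constant tends to zero. The hyperbolic filling converges to $S^1\times\R^n$, and the smaller black hole converges to the Riemannian Schwarzschild space
\begin{equation}\label{e:schw}
\Big(\R^2\times S^{n-1},\ V\,dt^2+V^{-1}ds^2+s^2g_{S^{n-1}}\Big),\qquad V=1-(s_h/s)^{n-2}.
\end{equation}
In this limit the classification problem takes the following form.

\begin{problem}\label{p:main}
{\it Is every complete Ricci-flat manifold asymptotic to $S^1\times\R^n$ either flat or isometric to \eqref{e:schw}?}
\end{problem}

For $n=3$ this is the untwisted case of the Riemannian black hole uniqueness problem, which goes back to \cite{GH,Lapedes}. If the end is twisted by a rotation of $\R^3$, there are many solutions: the Kerr metrics, the Chen-Teo metrics \cite{CT}, and the examples of Li and Sun \cite{LS} with arbitrary second Betti number. Li and Sun conjectured that uniqueness holds when there is no twist.

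The known results assume a circle action together with a further restriction. The static case, in which the orbits are orthogonal to hypersurfaces, is due to Bunting and Masood-ul-Alam \cite{BM} for $n=3$ and to \cite{Hwang,GIS} for $n\ge4$. In dimension four, Mars and Simon \cite{MS} removed staticity but required that the action have no isolated fixed points. Aksteiner, Andersson, Dahl, Nilsson and Simon \cite{AADNS} allowed isolated fixed points but prescribed the topology. Very recently, Andersson, Dahl and Nilsson \cite[Corollary 11.2]{ADN} proved the conjecture of Li and Sun for metrics with a $2$-torus action.

This paper solves Problem \ref{p:main} in all dimensions with the circle symmetry as the only hypothesis. We write $f=O_j(r^{-\tau})$ if $|\partial^if|\le Cr^{-\tau-i}$ for $0\le i\le j$, where $r=|x|$.

\begin{definition}\label{d:end}
Let $(X^{n+1},g)$ be complete and connected, with $n\ge3$. Suppose that the complement $E$ of a bounded open set is a principal circle bundle over $\{x\in\R^n:r\ge r_0\}$, and that the circle acts on $E$ by isometries. Let $\xi$ generate the action, with period $\beta$. Write
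\begin{equation}\label{e:KK}
g=N^2\theta^2+h,\qquad N=|\xi|,\quad \theta=N^{-2}\xi^\flat,\quad F=d\theta .
\end{equation}
We call $E$ a {\it circle-invariant ALF end} if, for some $\tau>\frac{n-2}2$,
\begin{equation}\label{e:decay}
h=\delta+O_2(r^{-\tau}),\qquad N=1+O_2(r^{-\tau}),\qquad F=O_1(r^{-\tau-1}).
\end{equation}
If moreover the bundle is trivial, which is automatic for $n\ge4$, we say that the end is {\it asymptotic to $S^1\times\R^n$}.
\end{definition}

Our first main result is the following.

\begin{Thm}\label{t:1}
Given $n\ge3$, let $(X^{n+1},g)$ be a complete Ricci-flat manifold with a circle-invariant end asymptotic to $S^1\times\R^n$. Then $(X,g)$ is isometric to the flat product $S^1\times\R^n$ or to the Schwarzschild space \eqref{e:schw}.
\end{Thm}

\begin{remark}
The symmetry is assumed only near infinity. We do not assume that $X$ is spin or simply connected. The extended action may a priori have exceptional orbits and any number of fixed components, of any codimension.
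\end{remark}

When $n=3$, the circle bundle can have a nonzero Euler number $k$. Recall that the {\it Gibbons-Hawking space} with distinct centers $p_1,\dots,p_\ell\in\R^3$ is given by
\begin{equation}\label{e:GH}
g=V\theta^2+V^{-1}\delta,\qquad V^{-1}=\varepsilon+\sum_{i=1}^\ell\frac{\beta}{4\pi|x-p_i|},\qquad d\theta=\pm*dV^{-1}.
\end{equation}
It is hyperk\"ahler. It is ALF if $\varepsilon=1$ and ALE if $\varepsilon=0$.

\begin{Thm}\label{t:2}
Let $(X^4,g)$ be a complete Ricci-flat manifold with a circle-invariant ALF end of Euler number $k\ne0$. Then $(X,g)$ is a Gibbons-Hawking space with $|k|$ centers, or $|k|=1$ and $(X,g)$ is the Taub-bolt space of \cite{Page}.
\end{Thm}

The same method applies when the orbits grow linearly. It gives a case of the conjecture of Bando, Kasue and Nakajima \cite{BKN} that simply connected Ricci-flat ALE four-manifolds are hyperk\"ahler. Unlike \cite{Nakajima}, we need no spin structure.

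\begin{Thm}\label{t:3}
Let $(X^4,g)$ be complete, connected and Ricci-flat. Suppose that the complement of a bounded open set is $E=\{z\in\mathbb C^2:|z|\ge R\}/\Z_k$, where $\Z_k$ acts by scalars. Suppose that on $E$ the metric is invariant under $z\mapsto e^{it}z$ and equals $\delta+O_2(|z|^{-2\tau})$ for some $\tau>1$. Then $(X,g)$ is an ALE Gibbons-Hawking space with $k$ centers.
\end{Thm}

\begin{remark}
These are theorems about the Ricci-flat limit of the filling problem. We do not classify the Poincar\'e-Einstein fillings of the cylinder for small $\lambda>0$, and we do not remove the symmetry hypothesis from Problem \ref{p:main}. See Section \ref{s:questions}.
\end{remark}

The proofs follow the conformal doubling method of \cite{BM}, applied to the orbit space $X/S^1$. In the ALF case with $n=3$, the conformal factors are those of Mars and Simon \cite{MS}. For $n\ge4$ we observe that the factors of \cite{BM} remain supersolutions in the presence of $F$. Kunduri and Lucietti \cite{KL} used a related sign to exclude magnetic fields in higher dimensions.

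The main obstacle is that the orbit space is singular. It has cone singularities at the fixed components of codimension at least four, and orbifold strata which can intersect and run into these cones. Proposition \ref{p:rigid} gives zero-mass rigidity for such spaces in every dimension. Its proof combines Lohkamp's compactification \cite{Lohkamp} with excision and smoothing arguments in the spirit of \cite{GL,LM}.

\subsection{Organization of the paper}

Section \ref{s:prelim} collects the facts we need about the action and the reduced equations. Section \ref{s:orbifold} proves the rigidity theorem for orbifolds. Theorems \ref{t:1}, \ref{t:2} and \ref{t:3} are proved in Section \ref{s:classification}. Section \ref{s:examples} discusses examples, and Section \ref{s:questions} lists some open questions.

\section{Preliminaries}\label{s:prelim}

In Sections \ref{s:prelim} and \ref{s:classification}, $(X,g)$ satisfies the hypotheses of one of the three theorems. We call the setting of Theorems \ref{t:1} and \ref{t:2} the {\it ALF case}, and that of Theorem \ref{t:3} the {\it ALE case}. In the ALE case, $\xi$ is the generator of $z\mapsto e^{it}z$, so that $\beta=2\pi/k$.

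\subsection{The circle action and its orbit space}

\begin{lemma}\label{l:pi1}
The group $\pi_1(X)$ is generated by a fiber of $E$, and $X$ is orientable. The circle action on $E$ extends to an effective isometric action on $X$. If it has a fixed point, then $X$ is simply connected.
\end{lemma}

\begin{proof}
Consider the covering of $X$ that corresponds to the image of $\pi_1(E)$. It contains an isometric copy of $E$. If the covering is nontrivial, the complement of this copy is unbounded, so the covering has at least two ends. By the Cheeger-Gromoll theorem it is the product of a line and a compact manifold. This contradicts the superlinear volume growth of $E$.

Hence $\pi_1(E)\to\pi_1(X)$ is onto. Since $E$ is orientable and $\pi_1(E)$ is generated by a fiber, the first sentence follows.

The metric is analytic \cite{DK}, so $\xi$ continues as a Killing field along every path \cite{Nomizu}. Loops in $E$ have trivial monodromy, so the continuation is single-valued. Its flow at time $\beta$ is an isometry which is the identity on $E$, and hence on $X$. Finally, if there is a fixed point, every orbit is homotopic to it.
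\end{proof}

The fixed set is a compact submanifold whose components have even codimension. We call those of codimension two {\it bolts} and the others {\it nuts}. Let $Q$ be the quotient by $S^1$ of the complement of the nuts. Away from the bolts, $Q$ is an oriented Riemannian orbifold with the metric $h$ of \eqref{e:KK}. The set $Q_{\rm reg}$ of free orbits is open, dense and connected.

\begin{lemma}\label{l:local}
\begin{enumerate}
\item Near a bolt, $Q$ is a manifold whose boundary is the bolt. The metric $h$ and all smooth invariant functions extend smoothly and evenly to the double of $Q$. The function $N$ extends smoothly and oddly, and $|\nabla N|=2\pi/\beta$ on the bolt.
\item Let $d$ be the distance to a nut of codimension $2j\ge4$. For small $d$ we have $|\nabla d|_h=1$ and $\Delta_hd=(2j-2)/d+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In normal exponential coordinates $(y,z)\in\R^{n-1}\times\mathbb C$ the action rotates $z$. The weight is $\pm1$ because the action is effective. On the slice $z=s\in\R$, the function $N^2/s^2$ is smooth, positive and equal to $(2\pi/\beta)^2$ at $s=0$. The restriction of $\xi^\flat$ to the slice is $O(s^2)$. Thus $h=g-N^{-2}\xi^\flat\otimes\xi^\flat$ is a smooth metric on the slice. The half turn acts by $s\mapsto-s$, which gives the parity statements.

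(2) We have $\Delta_hd=\Delta_gd-\partial_d\log N$. Here $\Delta_gd=(2j-1)/d+O(1)$. Also $\partial_d\log N=1/d+O(1)$, because the weights on the normal space are nonzero.
\end{proof}

\subsection{The reduced equations}

Put $|F|^2=F_{ij}F^{ij}$ and $(F\circ F)_{ij}=F_{il}F_j{}^l$. By O'Neill's formulas, $\Ric_g=0$ gives
\begin{equation}\label{e:red}
\Delta_hN=\tfrac14N^3|F|^2,\qquad \Ric_h=\frac{\nabla^2N}N+\tfrac12N^2F\circ F,\qquad R_h=\tfrac34N^2|F|^2
\end{equation}
on $Q_{\rm reg}$. The conformal metric $\gamma=N^{2/(n-2)}h$ therefore satisfies
\begin{equation}\label{e:ricgamma}
\Ric_\gamma=\frac{n-1}{n-2}(d\log N)^2+\tfrac12N^2F\circ F-\frac{N^2|F|^2}{4(n-2)}\,h .
\end{equation}
We write $V=N^2$. On $X$ we have $\Delta_gV=2|\nabla\xi|^2$.

Suppose now that $n=3$. The twist form $*(\xi^\flat\wedge d\xi^\flat)=\pm V^2*_\gamma F$ is smooth and closed on $X$, and it vanishes on $\xi$. By Lemma \ref{l:pi1} it equals $d\psi$ for a smooth invariant function $\psi$. The Ernst potentials $\E_\pm=V\pm\psi$ satisfy (see \cite{GH})
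\begin{equation}\label{e:ernst}
V\Delta_\gamma\E_\pm=|d\E_\pm|^2_\gamma,\qquad \Ric_\gamma=\frac{2\,d\E_+\,d\E_-}{(\E_++\E_-)^2}.
\end{equation}
The first equation says that $(\E_+,\E_-)$ is a harmonic map into the Lorentzian metric
\[
\mathcal G=\frac{d\E_+\,d\E_-}{(\E_++\E_-)^2}.
\]
Since $\Delta_g=V\Delta_\gamma$ on invariant functions, both $\E_\pm$ are subharmonic on $X$.

In the ALF case we normalize $\psi=O_2(r^{-\tau})$, so that $\E_\pm\to1$.

In the ALE case we take as coordinates on $E/S^1$ the components of the Hopf map, with $r=|z|^2/2$. After choosing the orientation,
\[
\gamma=\delta+O_2(r^{-\tau}),\qquad V=2r\big(1+O_2(r^{-\tau})\big),\qquad d\psi=-dV+O_1(r^{-\tau}).
\]
Since $\tau>1$, we can normalize $\psi$ so that $\E_+=O_2(r^{1-\tau})$. Then $\E_-=2V-\E_+$.

\subsection{The conformal Laplacian and the mass}

Let $c_n=\frac{4(n-1)}{n-2}$ and $L=-c_n\Delta+R$. On a compact Riemannian $n$-orbifold $O$ with boundary, define
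\[
\Y(\phi)=\int_O\big(c_n|\nabla\phi|^2+R\phi^2\big)+2\int_{\partial O}H\phi^2 .
\]
Here $H$ is the mean curvature for the outward normal $\nu$, so that Euclidean balls have $H>0$. We call $O$ {\it positive} if $\Y$ is positive definite. In that case the first eigenfunction of $\Y$ gives a conformal metric with $R>0$ and $H=0$.

For a smooth function $U>0$, integration by parts gives
\begin{equation}\label{e:ground}
\Y(Uv)=\int_O\big(c_nU^2|\nabla v|^2+U(LU)v^2\big)+\int_{\partial O}U\big(c_n\partial_\nu U+2HU\big)v^2 .
\end{equation}
The last bracket has the sign of the mean curvature of $\partial O$ in the metric $U^{4/(n-2)}h$.

We will use two known theorems.

\begin{theorem}[Schoen-Yau; \cite{SY1} for $n\le7$, \cite{SY2} in general]\label{t:SY}
If $M^n$ is a closed oriented manifold, then $T^n\#M$ has no metric of positive scalar curvature.
\end{theorem}

\begin{theorem}[\cite{MT}]\label{t:mass}
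If $h=\delta+O_2(r^{-\tau})$ with $\tau>\frac{n-2}2$, then as $\rho\to\infty$,
\[
\int_{r=\rho}(\partial_jh_{ij}-\partial_ih_{jj})\nu^i=-\frac2{n-2}\int_{r=\rho}\big(\Ric-\tfrac12Rh\big)(x,\nu)+o(1).
\]
\end{theorem}

We say that such an end has {\it zero mass} if the left side tends to zero.

\section{Scalar Curvature Rigidity for Orbifolds}\label{s:orbifold}

All orbifolds in this section are effective, connected, oriented and of dimension $n\ge3$. In particular, their singular strata have codimension at least two.

\subsection{Barriers}

The following notion lets us remove an incomplete end at an arbitrarily small cost.

\begin{definition}\label{d:barrier}
A {\it barrier} for an end of $(Z,\hh)$ is a smooth function $G>0$, defined far out in the end, with two properties.
\begin{enumerate}
\item $LG\ge0$.
\item For every $\epsilon>0$, the end can be cut off, arbitrarily far out, along a compact hypersurface that has positive mean curvature in the metric $(1+\epsilon G)^{4/(n-2)}\hh$. The normal points into the part removed.
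\end{enumerate}
\end{definition}

\begin{lemma}\label{l:tube}
Suppose that an end of $(Z,h)$ has the form $\{0<d<d_0\}$, where $d$ is smooth and has compact level sets. Assume that
\[
|\nabla d|=1,\qquad \Delta d=\frac{m-1}d+O(1),\qquad m\ge3 .
\]
Let $\hh=\phi^{4/(n-2)}h$ have nonnegative scalar curvature, where $|\nabla\log\phi|$ is bounded. Then the end has a barrier for $\hh$.
\end{lemma}

\begin{proof}
Since $m-1\le2(m-2)$, we can choose $a$ with
\[
\frac{(m-1)(n-2)}{2(n-1)}<a<m-2 .
\]
Let $G=d^{-a}$. Then
\[
\phi^{4/(n-2)}\Delta_{\hh}G=\Delta G+2\langle\nabla\log\phi,\nabla G\rangle=a\,d^{-a-2}\big(a-m+2+O(d)\big).
\]
This is negative for small $d$, which proves (1). For the normal $-\nabla d$, the mean curvature of a level set of $d$ in the metric $(1+\epsilon G)^{4/(n-2)}\hh$ has the sign of
\[
-\frac{m-1}d+\frac{2(n-1)}{n-2}\cdot\frac ad\cdot\frac{\epsilon G}{1+\epsilon G}+O(1).
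\]
For fixed $\epsilon$, this is positive when $d$ is small.
\end{proof}

\subsection{Connected sums with a torus}

\begin{proposition}\label{p:torus}
Let $O=T^n\#O'$, where $O'$ is a compact orbifold, possibly with boundary, and the sum is taken at a regular interior point. Then no metric on $O$ is positive.
\end{proposition}

\begin{proof}
We will use the following observation twice.

\medskip
\noindent$(*)$ {\it Let $h$ be a continuous, piecewise smooth metric on a closed orbifold, with $R\ge c>0$ on the pieces. Let $h_\delta$ be smooth metrics on orbifolds that are uniformly bi-Lipschitz to the given one. Suppose that $h_\delta=h$ outside a set $W_\delta$, that $\Vol(W_\delta)\to0$, and that $R_{h_\delta}\ge-C$. Then $h_\delta$ is positive for small $\delta$.}
\medskip

Indeed, H\"older's inequality gives
\[
\Y_{h_\delta}(\phi)\ge\int\big(c_n|\nabla\phi|^2+c\phi^2\big)-(C+c)\Vol(W_\delta)^{2/n}\|\phi\|^2_{2n/(n-2)},
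\]
and the Sobolev constants are uniform.

\medskip
\noindent{\bf Step 1: removing the boundary.} Suppose that $O$ is positive, and choose a conformal metric with $R>0$ and $H=0$. Near the boundary write it as $dt^2+h_t$. Then $\operatorname{tr}_{h_t}\partial_th_t=O(t)$.

On the double, replace $dt^2+h_{|t|}$ by $dt^2+h_{f(t)}$. Here $f\ge0$ is smooth and even, $f(t)=|t|$ for $|t|\ge\delta$, $|f'|\le1$, and $|f''|\le C/\delta$. The only term of the scalar curvature that contains $f''$ is $-f''\,(\operatorname{tr}_{h_t}\partial_th_t)|_{t=f}$, and this term is bounded. By $(*)$ the double is positive.

The double is again a connected sum with $T^n$, and it has the same isotropy groups. So we may always assume that $O$ is closed and $R>0$.

\medskip
\noindent{\bf Step 2: induction.} We argue by induction on the largest order $q$ of an isotropy group. The case $q=1$ is Theorem \ref{t:SY}.

Let $q\ge2$. In a chart $\R^n/\Gamma$ with $|\Gamma|=q$, the points with isotropy of order $q$ form the fixed subspace of $\Gamma$. Hence all such points form a compact totally geodesic submanifold $S$, whose components may have different dimensions.

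Consider first a component of codimension two. Its isotropy group is $\Z_q$, acting by rotations of the normal plane. Let $\rho$ be the distance to the component. Since it is totally geodesic,
\[
h=h_S+d\rho^2+(\rho/q)^2\vartheta^2+O_2(\rho^2).
\]
Here $\vartheta$ is the connection form of the normal circle bundle, with period $2\pi$, defined up to sign.

Cut off the error term on $\delta\le\rho\le2\delta$. This keeps the curvature bounded. Next choose $\rho_0\in(0,1)$ and a smooth concave function $f$ on $[\rho_0,\infty)$ with $f(\rho)=\rho-\rho_0$ near $\rho_0$ and $f(\rho)=\rho/q$ for $\rho\ge1$. Put $f_\delta(\rho)=\delta f(\rho/\delta)$, and on $\rho\le\delta$ use the metric $h_S+d\rho^2+f_\delta^2\vartheta^2$. It closes up smoothly at $\rho=\delta\rho_0$. Its scalar curvature is
\[
R_{h_S}-2f_\delta''/f_\delta-\tfrac14f_\delta^2|d\vartheta|^2\ge-C .
\]
By $(*)$ we obtain a positive orbifold in which this component is no longer singular. We do this for all components of codimension two, and then restore $R>0$ by a conformal change.

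Each remaining component of $S$ has codimension $m\ge3$. Lemma \ref{l:tube} applies to the distance from it and gives a barrier $G$. Let $U=1+\epsilon\sum\zeta G$, where each cutoff function $\zeta$ equals $1$ near its component. Since $R>0$, we have $LU>0$ for small $\epsilon$.

Now remove thin tubes around these components, as in Definition \ref{d:barrier}. By \eqref{e:ground} the remaining orbifold is positive. It is a connected sum with $T^n$, and all its isotropy groups have order less than $q$. This contradicts the induction hypothesis.
\end{proof}

\subsection{Rigidity for zero mass}

\begin{proposition}\label{p:rigid}
Let $(Z,\hh)$ be a Riemannian orbifold without boundary, not necessarily complete, with finitely many ends and $R\ge0$. Suppose that one end is $\{x\in\R^n:r\ge r_0\}$, that $\hh=\delta+O_2(r^{-\tau})$ there with $\tau>\frac{n-2}2$, and that this end has zero mass. If every other end has a barrier, then $\Ric_{\hh}\equiv0$.
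\end{proposition}

\begin{proof}
Suppose not. We first choose a ball $D$ of regular points and, for small $s>0$, a metric $h_s$ and a function $P_s$. Let $0\le\eta\le1$ be a bump function supported in $D$.
\begin{itemize}
\item If $R\not\equiv0$, take $D$ where $R>0$, and put $h_s=\hh$ and $P_s=s\eta R$.
\item If $R\equiv0$, take $D$ where $\Ric\ne0$, and put $h_s=\hh-s\eta\Ric$ and $P_s=R_{h_s}$. Then $\int P_s=s\int\eta|\Ric|^2+O(s^2)$.
\end{itemize}
In both cases $P_s$ is supported in $D$, and
\begin{equation}\label{e:Ps}
R_{h_s}\ge P_s,\qquad |P_s|\le Cs,\qquad \int P_s\ge s/C .
\end{equation}

On each of the other ends, fix a barrier $G$ and a cutoff function $\zeta$ that equals $1$ far out and vanishes near $D$. Let $A$ be a compact set containing the supports of all the $d\zeta$. Put
\[
U=1+s^2\sum\zeta G .
\]
Where $\zeta=1$ we have $LU=R+s^2LG\ge0$. On $A$ we have $U\,LU\ge-Cs^2$. Cut off each of these ends beyond $A$, as in Definition \ref{d:barrier} with $\epsilon=s^2$.

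In the Euclidean end, interpolate between $\hh$ and $\delta$ on the annulus $A_\rho=\{\rho\le r\le2\rho\}$, using a cutoff function of $r/\rho$. The resulting scalar curvature $R_\rho$ is $O(\rho^{-\tau-2})$ on $A_\rho$. Up to an error $O(\rho^{-2\tau-2})$, it is the Euclidean divergence of the mass integrand. Since the mass is zero and $\tau>\frac{n-2}2$,
\begin{equation}\label{e:Rrho}
\int_{A_\rho}R_\rho\to0,\qquad \|R_\rho\|_{L^{2n/(n+2)}(A_\rho)}+\|R_\rho\|_{L^{n/2}(A_\rho)}\to0
\end{equation}
as $\rho\to\infty$. The metric is flat for $r\ge2\rho$. Truncate it along a large cube and identify opposite faces. This gives a compact orbifold $O=T^n\#O'$ with boundary.

We claim that $O$ is positive. By \eqref{e:ground} and $U\ge1$,
\begin{equation}\label{e:P}
\Y(Uv)\ge\int_O\big(c_n|\nabla v|^2+Pv^2\big),\qquad P=P_s-Cs^2\mathbf 1_A+R_\rho\mathbf 1_{A_\rho}.
\end{equation}
Let $K_\rho$ be a compact connected region containing $D$ and $A$, bounded by $\{r=2\rho\}$ and by fixed hypersurfaces in the other ends. We may assume that those ends were cut off beyond $K_\rho$. Let $\bar v$ be the mean of $v$ over $A_\rho$. Then
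\begin{equation}\label{e:sob}
\|v-\bar v\|_{L^{2n/(n-2)}(K_\rho)}\le C\|\nabla v\|_{L^2(K_\rho)},
\end{equation}
with $C$ independent of $s$ and $\rho$. To see this, cut off $v-\bar v$ on $A_\rho$, using the scale-invariant Sobolev-Poincar\'e inequality there. Then apply the Sobolev inequality on $\bigcup_\rho K_\rho$ for functions that vanish for large $r$.

By \eqref{e:Ps} and \eqref{e:Rrho}, if $s$ is small and then $\rho$ is large,
\[
\int P\ge s/C,\qquad \|P\|_{2n/(n+2)}+\|P\|_{n/2}\le Cs .
\]
Expand $v=\bar v+(v-\bar v)$ in \eqref{e:P}, and use H\"older's inequality and \eqref{e:sob}. With $\|\nabla v\|$ the norm in $L^2(O)$, we obtain
\begin{align*}
\Y(Uv)&\ge c_n\|\nabla v\|^2+\frac sC\,\bar v^2-Cs|\bar v|\,\|\nabla v\|-Cs\|\nabla v\|^2\\
&\ge\frac{c_n}2\|\nabla v\|^2+\Big(\frac sC-C's^2\Big)\bar v^2 .
\end{align*}
For small $s$ this is positive unless $v=0$. So $O$ is positive, which contradicts Proposition \ref{p:torus}.
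\end{proof}

\section{Conformal Doubling and Classification}\label{s:classification}

We first dispose of the cases in which the conformal factors degenerate. We then double the orbit space and apply Proposition \ref{p:rigid}.

\subsection{The flat and half-flat cases}

\begin{lemma}\label{l:parallel}
If $\xi$ is parallel, then $X$ is the flat product $S^1\times\R^n$.
\end{lemma}

\begin{proof}
We are necessarily in the ALF case. The universal cover splits as $\R\times Y$, and $\xi$ generates the translations. By Lemma \ref{l:pi1}, the deck group is generated by the translation by $\beta$. Thus $X=S^1\times Y$, where $Y=Q$ is Ricci-flat and has asymptotic volume ratio $1$. Bishop's theorem gives $Y=\R^n$.
\end{proof}

\begin{lemma}\label{l:halfflat}
Let $n=3$. If $\xi$ is not parallel and one of $\E_\pm$ is constant, then $X$ is a Gibbons-Hawking space with $|k|\ge1$ centers.
\end{lemma}

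\begin{proof}
By \eqref{e:ernst}, $V^{-1}$ is harmonic where $V>0$. If there were no fixed point, $V^{-1}$ would be constant by the maximum principle, and $\xi$ would be parallel. So there is a fixed point, and $X$ is simply connected.

The forms $d\E_\pm$ are constant multiples of the contractions of $\xi$ with the two halves of $d\xi^\flat$. We may therefore orient $X$ so that the self-dual part of $\nabla\xi$ vanishes. Differentiating, with the identity $\nabla_Y\nabla\xi=\operatorname{Rm}(Y,\xi)$, gives $W^+=0$. Hence $X$ is hyperk\"ahler, and the action preserves the complex structures $I,J,K$.

An isotropy element at a point where $\xi\ne0$ fixes $\xi,I\xi,J\xi,K\xi$, so it is trivial. At a fixed point the isotropy representation lies in $SU(2)$, so it is the Hopf action. Consequently the moment map induces a local homeomorphism $X/S^1\to\R^3$, which pulls $\delta$ back to $\gamma$. It is a local isometry of complete length spaces, hence an isometry.

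The function $V^{-1}$ is positive and harmonic off the images $p_i$ of the fixed points. It tends to $1$ or $0$ at infinity. The form $F=\pm*dV^{-1}$ has flux $\pm\beta$ around each $p_i$ and flux $\pm k\beta$ at infinity. B\^ocher's theorem now gives \eqref{e:GH} with $\ell=|k|$.
\end{proof}

For the rest of this section we assume that $\xi$ is not parallel. If $n=3$, we also assume that neither of $\E_\pm$ is constant.

\subsection{The conformal factors}

\begin{proposition}\label{p:factors}
There is a smooth invariant function $\Theta>N$ on $X$ with the following properties. Define $\chi>0$ off the fixed set by $\cosh\chi=\Theta/N$, and put
\begin{equation}\label{e:hhat}
\hh_+=\cosh^{\frac4{n-2}}\big(\tfrac\chi2\big)\,\gamma,\qquad \hh_-=\sinh^{\frac4{n-2}}\big(\tfrac\chi2\big)\,\gamma,
\end{equation}
so that $\hh_\pm=\big(\frac{\Theta\pm N}2\big)^{2/(n-2)}h$. Then:
\begin{enumerate}
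\item Both $\hh_+$ and $\hh_-$ have nonnegative scalar curvature.
\item At infinity, $\chi\to0$ and $|\nabla\chi|_\gamma=o(r^{-1})$. Moreover, $\hh_+=\delta+O_2(r^{-\tau})$, and $\hh_+$ has zero mass.
\item If $\hh_+$ is scalar-flat, then there are no nuts, and $\chi$ is harmonic on $X$ off the fixed set.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf The case $n\ge4$.} The function $V$ is subharmonic, nonconstant, and tends to $1$. Hence $N<1$. Take $\Theta=(1+N^2)/2$. Then $\chi=-\log N$ and $\hh_\pm=\big(\frac{1\pm N}2\big)^{4/(n-2)}h$. By \eqref{e:red},
\begin{equation}\label{e:high}
L_h(1\pm N)=\frac{N^2|F|^2}4\Big(3\mp\frac{n+2}{n-2}N\Big).
\end{equation}
The bracket is positive because $n\ge4$ and $N<1$. This proves (1).

If $\hh_+$ is scalar-flat, then $F=0$, and so $\Delta_g\log N=\Delta_hN/N=0$. Also $\xi^\flat\wedge d\xi^\flat=V^2\theta\wedge F=0$. This is impossible near a nut, where $d\xi^\flat$ has rank at least four. This proves (3).

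\medskip
\noindent{\bf The case $n=3$.} In the ALF case, the strong maximum principle gives $\E_\pm<1$. Hence $\E_\mp=2V-\E_\pm>-1$ everywhere on $X$, including the fixed set. We put
\[
w_\pm=\frac{1-\E_\pm}{1+\E_\pm},\qquad \Theta=\tfrac12\sqrt{(1+\E_+)(1+\E_-)} .
\]
In the ALE case, the strong maximum principle gives $\E_+<0$, and hence $\E_->0$. We put
\[
w_+=-\E_+,\qquad w_-=1/\E_-,\qquad \Theta=\sqrt{\E_-/2}.
\]
In both cases $w_\pm$ and $\Theta$ are smooth and positive on $X$, and
\[
1-w_+w_-=\frac{N^2}{\Theta^2},\qquad \mathcal G=\frac{dw_+\,dw_-}{(1-w_+w_-)^2}.
\]
In particular $\Theta>N$, and $w_\pm=e^{\pm\alpha}\tanh\chi$ for a smooth function $\alpha$ on $X$.

In these coordinates $\mathcal G=d\chi^2-f^2d\alpha^2$, where $f=\sinh\chi\cosh\chi$. So \eqref{e:ernst} gives
\begin{equation}\label{e:chi}
R_\gamma=2|d\chi|^2-2f^2|d\alpha|^2,\qquad \Delta_\gamma\chi=-f\cosh(2\chi)\,|d\alpha|^2 .
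\end{equation}
Apply $L_\gamma=-8\Delta_\gamma+R_\gamma$ to $\cosh(\chi/2)$ and $\sinh(\chi/2)$. The terms in $|d\chi|^2$ cancel. With $c=\cosh\chi>1$, what remains is
\begin{equation}\label{e:low}
\begin{aligned}
L_\gamma\cosh\tfrac\chi2&=2f\sinh\tfrac\chi2\,(3c+2)(c-1)\,|d\alpha|^2,\\
L_\gamma\sinh\tfrac\chi2&=2f\cosh\tfrac\chi2\,(3c-2)(c+1)\,|d\alpha|^2 .
\end{aligned}
\end{equation}
This proves (1).

If $\hh_+$ is scalar-flat, then $\alpha$ is constant, and $\chi$ is harmonic by \eqref{e:chi}. Moreover $w_+=e^{2\alpha}w_-$, so $\E_+$ is a M\"obius function of $\E_-$.

Suppose that there is a nut. In normal coordinates there, $\xi$ rotates $z_1$ and $z_2$ with nonzero speeds $p$ and $q$. After possibly changing the sign of $q$, the quadratic parts of $V$ and $\psi$ are $p^2|z_1|^2+q^2|z_2|^2$ and $pq(|z_1|^2+|z_2|^2)$. So the quadratic parts of $\E_\pm$ are
\[
(p\pm q)\big(p|z_1|^2\pm q|z_2|^2\big).
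\]
They must be proportional, with a factor $\kappa\ne0$. This gives $p+q=\kappa(p-q)$ and $p+q=-\kappa(p-q)$. Hence $p=q=0$, a contradiction. This proves (3).

\medskip
\noindent{\bf Asymptotics.} Put $\sigma=2\tau$ in the ALF case and $\sigma=\tau$ in the ALE case. In both cases $\sigma>n-2$. By \eqref{e:ricgamma} and \eqref{e:ernst},
\[
\Ric_\gamma=O(r^{-\sigma-2}).
\]
So $\gamma$ has zero mass by Theorem \ref{t:mass}. Next, $\cosh\chi=1+O_2(r^{-\sigma})$, since it equals $1+(1-N)^2/2N$ for $n\ge4$ and $(1-w_+w_-)^{-1/2}$ for $n=3$. Hence $\chi\to0$, and $\hh_+$ also has zero mass.

The gradient estimate for $\chi$ is part of \eqref{e:decay} if $n\ge4$. Let $n=3$. By \eqref{e:ernst}, each of the positive functions $1-\E_\pm$ (in the ALF case) and $-\E_+$ (in the ALE case) solves a linear equation $\Delta_\gamma u=\langle b,\nabla u\rangle$ with $|b|=O(r^{-1-\tau})$. The Harnack inequality and the interior gradient estimate give $|\nabla\log u|\le C/r$. In the ALE case, $|\nabla\log\E_-|\le C/r$ holds directly. Thus $|\nabla\log w_\pm|\le C/r$, and so $|\nabla\chi|\le C\chi/r$.
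\end{proof}

\subsection{The doubled orbit space}

\begin{proposition}\label{p:double}
The fixed set is a nonempty union of bolts, and both $\hh_+$ and $\hh_-$ are Ricci-flat on $Q_{\rm reg}$.
\end{proposition}

\begin{proof}
If there is no bolt, let $(Z,\hh)=(Q,\hh_+)$. Otherwise, let $Z$ be the double of $Q$ along the bolts, with the metric $\hh_+$ on one sheet and $\hh_-$ on the other. By Lemma \ref{l:local}(1), this is the smooth metric
\[
\hh=\Big(\frac{\Theta+N}2\Big)^{2/(n-2)}h,
\]
where $\Theta$ is extended evenly and $N$ oddly.

In either case $Z$ is a connected oriented orbifold without boundary, and its scalar curvature is nonnegative. The end at infinity of the first sheet has zero mass. We check that the other ends have barriers.

Each nut gives one end on each sheet. Near the nut, $\Theta\pm N$ is Lipschitz and bounded away from zero. By Lemma \ref{l:local}(2), Lemma \ref{l:tube} applies with $m=2j-1\ge3$.

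On the end at infinity of the second sheet, take $G=\coth(\chi/2)$. The metric $G^{4/(n-2)}\hh_-=\hh_+$ has nonnegative scalar curvature, so $L_{\hh_-}G\ge0$. Also,
\[
(1+\epsilon G)^{\frac4{n-2}}\hh_-=\big(\sinh\tfrac\chi2+\epsilon\cosh\tfrac\chi2\big)^{\frac4{n-2}}\gamma .
\]
By Proposition \ref{p:factors}(2), the base of this conformal factor tends to $\epsilon$ and has gradient $o(r^{-1})$. So large coordinate spheres have positive mean curvature.

Proposition \ref{p:rigid} now shows that $\hh$ is Ricci-flat. By Proposition \ref{p:factors}(3), there are no nuts. If there were no bolt either, $\chi$ would be a positive harmonic function on $X$ tending to zero at infinity, which is impossible. So there is a bolt, and $Z$ contains both sheets.
\end{proof}

\subsection{Identification of the metric}

\begin{lemma}\label{l:cone}
There are a constant $\varrho_0>0$ and a function $\varrho$ on $Q_{\rm reg}$ such that
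\[
\tanh(\chi/2)=(\varrho_0/\varrho)^{n-2},\qquad |\nabla\varrho|_{\hh_+}=1 .
\]
Near infinity, $\hh_+=d\varrho^2+\varrho^2g_{S^{n-1}}$.
\end{lemma}

\begin{proof}
We have $\hh_-=\varphi^{-2}\hh_+$, where $\varphi=\coth^{2/(n-2)}(\chi/2)$. Both metrics are Ricci-flat. So, with respect to $\hh_+$,
\[
(n-2)\nabla^2\varphi+\Big(\Delta\varphi-(n-1)\frac{|\nabla\varphi|^2}\varphi\Big)\hh_+=0 .
\]
Thus $\nabla^2\varphi=2b\,\hh_+$ and $|\nabla\varphi|^2=4b\varphi$ for some function $b$. Differentiating the second equation and using the first gives $\nabla b=0$. Since $\varphi$ is not constant, $b>0$.

Put $\varrho_0=b^{-1/2}$ and $\varrho=\varrho_0\sqrt\varphi$. Then $|\nabla\varrho|=1$ and $\nabla^2\varrho^2=2\hh_+$. As $\varrho\to\infty$ at infinity, the end is a cone $d\varrho^2+\varrho^2\gamma_0$ over a closed manifold. This manifold is connected and simply connected, because the end is that of $\R^n$.

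The curvature of $\hh_+$ is $O(r^{-2-\tau})$, and $\varrho\le Cr$. The curvature of a cone scales like $\varrho^{-2}$ along each ray, so the cone is flat. Hence $\gamma_0$ is the unit sphere.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:1}, \ref{t:2} and \ref{t:3}]
By Lemmas \ref{l:parallel} and \ref{l:halfflat}, we may work under the standing assumption of this section. There is a bolt, so $X$ is simply connected.

An isometry between connected open subsets of two complete, simply connected, analytic Riemannian manifolds extends to a global isometry \cite[Chapter VI, Corollary 6.4]{KN}. So it is enough to identify $g$ on a small open set near infinity. There $g$ is determined by $N$, $h$ and $F$.

\medskip
\noindent{\bf The case $n\ge4$.} By \eqref{e:high} we have $F=0$. Lemma \ref{l:cone} gives
\[
N=\frac{1-(\varrho_0/\varrho)^{n-2}}{1+(\varrho_0/\varrho)^{n-2}},\qquad h=\big(1+(\varrho_0/\varrho)^{n-2}\big)^{\frac4{n-2}}\big(d\varrho^2+\varrho^2g_{S^{n-1}}\big).
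\]
This is \eqref{e:schw} in isotropic coordinates.

\medskip
\noindent{\bf The case $n=3$.} By \eqref{e:low}, $\alpha$ is constant. Put $y=\varrho+\varrho_0^2/\varrho$ and $\mu=2\varrho_0$. Since $\gamma=(1-\varrho_0^2/\varrho^2)^2\hh_+$, we have
\[
|\nabla y|_\gamma=1,\qquad \tanh\chi=\frac\mu y,\qquad w_\pm=\frac{\mu e^{\pm\alpha}}y
\]
on all of $Q_{\rm reg}$. Near infinity, $\gamma=dy^2+(y^2-\mu^2)g_{S^2}$.

So $V$ and $\psi$ are functions of $y$. The closed form $F=\pm V^{-2}*_\gamma d\psi$ is then a constant multiple of the area form $dA$ of $S^2$. The bolts lie at $y=\mu$, and $|\nabla N|_h=\frac12|V'(y)|$. By Lemma \ref{l:local}(1),
\begin{equation}\label{e:period}
2\pi/\beta=\tfrac12V'(\mu).
\end{equation}

In the ALF case, put $m=\mu\cosh\alpha$ and $\nu=\mu\sinh\alpha$. Then
\[
V=\frac{y^2-\mu^2}{(y+m)^2-\nu^2},\qquad \psi=\frac{-2\nu y}{(y+m)^2-\nu^2},\qquad F=\pm2\nu\,dA .
\]
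With $s=y+m$, the metric near infinity is
\begin{equation}\label{e:taub}
g=V\theta^2+\frac{ds^2}V+(s^2-\nu^2)g_{S^2},\qquad V=\frac{s^2-2ms+\nu^2}{s^2-\nu^2}.
\end{equation}
The flux of $F$ gives $|k|\beta=8\pi|\nu|$, and \eqref{e:period} gives $\beta=4\pi(m+\mu)$. Therefore
\[
|k|=\frac{2|\nu|}{m+\mu}<2 .
\]
If $k=0$, then $\nu=0$, and \eqref{e:taub} is the Schwarzschild metric. If $|k|=1$, then $m+\mu=2|\nu|$ and $m-\mu=\nu^2/(m+\mu)=|\nu|/2$. So $m=\frac54|\nu|$, and \eqref{e:taub} is the Taub-bolt metric. This proves Theorems \ref{t:1} and \ref{t:2}.

In the ALE case, $V=\frac12(w_-^{-1}-w_+)$ is a constant multiple of $(y^2-\mu^2)/y$. Since $|\nabla V|_\gamma\to2$ at infinity, $V=2(y^2-\mu^2)/y$. Then \eqref{e:period} gives $\beta=\pi$, so $k=2$. The flux condition gives $F=\pm\frac12dA$. With $y=s^2/2$ and $a^2=2\mu$,
\[
g=s^2\Big(1-\frac{a^4}{s^4}\Big)\theta^2+\Big(1-\frac{a^4}{s^4}\Big)^{-1}ds^2+\frac{s^2}4g_{S^2}.
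\]
This is the Eguchi-Hanson metric. With respect to a different circle action, it is the ALE Gibbons-Hawking space with two centers. This proves Theorem \ref{t:3}.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{AdS-Schwarzschild metrics}

The AdS-Schwarzschild metric with horizon radius $s_h$ has the form \eqref{e:schw}, with
\[
V=1+s^2-(s_h^{n-2}+s_h^n)s^{2-n}.
\]
It is smooth, with conformal infinity $S^1(\lambda)\times S^{n-1}$, exactly when
\[
2\lambda^{-1}=ns_h+(n-2)/s_h .
\]
For small $\lambda$, the smaller root satisfies $s_h/\lambda\to(n-2)/2$. After rescaling by $\lambda^{-2}$, the term $s^2$ in $V$ disappears in the limit, and one obtains the Schwarzschild space with $\beta=2\pi$.

By Theorem \ref{t:1}, this is the only non-flat limit of rescaled circle-invariant fillings that is asymptotic to $S^1\times\R^n$ in the sense of Definition \ref{d:end}.

\subsection{Twisted ends}

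The Kerr metrics and the metrics of \cite{CT,LS} are asymptotic to quotients of $\R\times\R^3$ by a screw motion. They carry a bounded Killing field, and the local identities \eqref{e:low} hold for them as well.

What fails is the global structure. If the angle of the screw motion is an irrational multiple of $2\pi$, the generic orbits do not close. If it is a nontrivial rational multiple, the orbit space is asymptotic to $\R^3/\Z_q$ with $q\ge2$, and Proposition \ref{p:rigid} does not apply. So Theorem \ref{t:1} is false for twisted ends.

\subsection{The role of the dimension}

For $n=3$ the bracket in \eqref{e:high} is $3-5N$, which is negative near infinity. This is not a defect of the estimate. The Gibbons-Hawking spaces satisfy \eqref{e:decay} and have $F\ne0$, so no argument can give $F=0$ for all ALF ends when $n=3$. The factors in \eqref{e:low} single out these spaces as the case $w_+w_-\equiv0$.

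\section{Discussions and Questions}\label{s:questions}

\subsection{Poincar\'e-Einstein fillings}

The original problem for the cylinder is open even under the symmetry assumption of this paper.

\begin{question}
Let $X$ be a Poincar\'e-Einstein filling of $S^1(\lambda)\times S^{n-1}$ to which the rotation of the circle extends. Must $X$ be hyperbolic or AdS-Schwarzschild?
\end{question}

Section \ref{s:orbifold} does not use the Einstein equation, so it can still treat the singularities of the orbit space. What is missing is a replacement for \eqref{e:high} and \eqref{e:low} when $N$ is unbounded.

\subsection{Removing the symmetry}

By Theorem \ref{t:1}, Problem \ref{p:main} is now reduced to a question about the end alone.

\begin{question}
Does a complete Ricci-flat manifold asymptotic to $S^1\times\R^n$ always have a circle-invariant end?
\end{question}

A proof would have to use the particular geometry at infinity, since boundary Killing fields of Poincar\'e-Einstein manifolds do not extend in general \cite{Delay}.

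\subsection{Rational twists}

\begin{question}
Does a Ricci-flat four-manifold with a rationally twisted end and a bounded Killing field always admit an isometric $2$-torus action?
\end{question}

An affirmative answer would reduce the twisted case to the toric theory of \cite{LS,ADN}.

\end{document}
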